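\documentclass[10pt,a4paper]{amsart}

\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{set}[thm]{Setting}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}

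\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ann}{Ann}

\title[Kobayashi's conjecture on associated varieties]{Branching laws and Kobayashi's conjecture on associated varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kobayashi's conjecture on associated varieties: if an irreducible $(\fg',K')$-module $Y$ embeds into an irreducible $(\fg,K)$-module $X$, then the associated variety of $Y$ is the projection of that of $X$. The reductive subgroup is arbitrary and unitarity is not needed. For restrictions which are not discretely decomposable we prove the same equality up to closure.\\
We also show that a restriction is discretely decomposable exactly when one quadratic form vanishes on the associated variety.
\end{abstract}

\maketitle

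\section{Introduction}\label{sec:intro}

Let $G$ be a connected real reductive Lie group, not necessarily linear, with Cartan involution $\theta$. Put $K=G^\theta$ and let $\fg=\fk+\fp$ be the Cartan decomposition. By a \emph{reductive subgroup} we mean a closed $\theta$-stable subgroup $G'$ such that $K'=G'\cap K$ has finitely many connected components. Its Lie algebra is $\fg'=\fk'+\fp'$.

\begin{de}
The restriction of a $(\fg,K)$-module $X$ to $\fg'$ is \emph{discretely decomposable} if $X$ is an increasing union of $\fg'$-submodules of finite length.
\end{de}

Kobayashi~\cite{Kob98} studied such restrictions by means of the associated variety $\V_{\fg_\C}(X)\subset\fg_\C^*$ and the restriction map $\pr_{\fg\to\fg'}\colon\fg_\C^*\to(\fg'_\C)^*$. For irreducible $X$ he proved that all irreducible submodules $Y$ of $X|_{\fg'}$ have the same associated variety, and that it contains the projection of $\V_{\fg_\C}(X)$ (\cite[Theorems 3.1 and 3.7]{Kob98}). He later predicted equality.

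\begin{conj}[{\cite[Conjecture 5.11]{Kob11}}]\label{conj}
If an irreducible unitarizable $(\fg,K)$-module $X$ and an irreducible $(\fg',K')$-module $Y$ satisfy $\Hom_{\fg'}(Y,X)\neq0$, then
\begin{equation}\label{eq:conj}
\pr_{\fg\to\fg'}(\V_{\fg_\C}(X))=\V_{\fg'_\C}(Y).
\end{equation}
\end{conj}

The equality has been verified for several families. It is known for the oscillator representation and compact dual pairs (see \cite[Proposition 5.12]{Kob11}). For symmetric pairs it is known for the minimal representation of $O(p,q)$ \cite{KO03}, for generalized Verma modules \cite{Kob12} and for the modules $A_{\mathfrak q}(\lambda)$ \cite{Osh15}. M\"ollers and Oshima \cite[Section 7]{MO} treated highest weight modules for holomorphic pairs, and minimal holomorphic representations for non-holomorphic symmetric pairs. He~\cite{He} added the minimal holomorphic representation for the pair $(\mathfrak e_{6(-14)},\mathfrak{so}(8,1))$. Kitagawa~\cite{Kit24} asked when the equality holds, up to closure, for restrictions that need not be discrete, and obtained partial results.

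The purpose of this paper is to prove the conjecture in general, together with its analogue for non-discrete restrictions.

\subsection{Kobayashi's conjecture}
Our main result is the following.

\begin{thm}\label{thm:main}
Let $G'$ be any reductive subgroup of $G$, let $X$ be an irreducible $(\fg,K)$-module and $Y$ an irreducible $(\fg',K')$-module with $\Hom_{\fg'}(Y,X)\neq0$. Then \eqref{eq:conj} holds. In particular, Conjecture~\ref{conj} is true.
\end{thm}

The proof has two independent parts:
\begin{itemize}
\item the equality holds after taking the closure of the left hand side; this is proved by reduction modulo a prime (Sections~\ref{sec:restr}--\ref{sec:proofs});
\item the left hand side is closed; this is proved by minimizing the norm on the fibers of the projection (Section~\ref{sec:closed}).
\end{itemize}
The second part is a real issue. Arguments with annihilator ideals see only the closure, and the projection of an associated variety need not be closed (Section~\ref{subsec:examples}).

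\subsection{Arbitrary restrictions}
The first part requires neither a discrete restriction nor a reductive subalgebra. Call a complex subalgebra $\fh_\C\subset\fg_\C$ \emph{splittable} if it is spanned by semisimple and nilpotent elements of $\fg_\C$. It need not be defined over $\R$. Algebraic subalgebras are splittable, and so is $\fg'_\C$.

\begin{thm}\label{thm:closure}
Let $X$ be a $(\fg,K)$-module of finite length and $\fh_\C\subset\fg_\C$ a splittable subalgebra.
\begin{enumerate}[\rm(1)]
\item If $Y\subset X$ is a finitely generated $\fh_\C$-submodule, then
\[\V_{\fh_\C}(Y)\subset\overline{\pr_{\fg\to\fh}(\V_{\fg_\C}(X))}.\]
Equality holds if $Y$ generates $X$ over $\fg_\C$, for instance if $X$ is irreducible and $Y\neq0$.
\item $X$ is finitely generated over $U(\fh_\C)$ if and only if $\V_{\fg_\C}(X)\cap\fh_\C^\perp\subset\{0\}$.
\end{enumerate}
\end{thm}

Part (1) answers Kitagawa's question for restrictions of Harish-Chandra modules. It has a local counterpart for regular holonomic $\mathcal D$-modules, Sabbah's theorem on relative characteristic varieties \cite[Th\'eor\`eme 3.2]{Sab87}, which we do not use. The ``if'' direction of (2) is due to Yamashita~\cite{Yam94}. Our proof uses the $p$-support, a familiar tool in the theory of primitive ideals and of $\mathcal D$-modules (see e.g.\ \cite{Bit19,Pre07}). The $p$-support behaves well under restriction to a subalgebra, and for a suitable prime it turns out to coincide with the associated variety.

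\subsection{Discrete decomposability}
Kobayashi showed that a discretely decomposable restriction forces the projection of $\V_{\fg_\C}(X)$ to consist of nilpotent elements \cite{Kob98}, and conjectured the converse \cite[Conjecture B]{Kob00}. Kitagawa~\cite{Kit26} recently proved the converse for all groups satisfying the Schmid--Vilonen theorem, in particular for linear groups. His proof goes through a classification, part of which is done by computer. Our two steps give a uniform proof for all $G$, and reduce the criterion to a single quadratic equation (Theorem~\ref{thm:criterion}).

\section{Preliminaries}\label{sec:pre}

Let $\fl$ be a finite-dimensional Lie algebra over an algebraically closed field, and let $U_d(\fl)$ be the standard filtration of $U(\fl)$. For a left ideal $J\subset U(\fl)$ we denote by $\V(J)\subset\fl^*$ the zero set of $\gr J\subset S(\fl)$. Suppose that an $\fl$-module $Y$ is generated by a finite-dimensional subspace $Y_0$, and put $J=\Ann_{U(\fl)}(Y_0)$. Then $U(\fl)/J$ embeds in a finite sum of copies of $Y$, and $Y$ is a quotient of a finite sum of copies of $U(\fl)/J$. Hence
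\begin{equation}\label{eq:ann}
\V_\fl(Y)=\V(\Ann_{U(\fl)}(Y_0)).
\end{equation}

Fix an invariant and $\theta$-invariant symmetric bilinear form $B$ on $\fg$, negative definite on $\fk$ and positive definite on $\fp$, and extend it bilinearly to $\fg_\C$. It identifies $\fg_\C^*$ with $\fg_\C$ and $(\fg'_\C)^*$ with $\fg'_\C$. The map $\pr_{\fg\to\fg'}$ becomes the orthogonal projection
\[P\colon\fg_\C\to\fg'_\C,\]
which commutes with $\theta$, with $\ad(\fg'_\C)$ and with the conjugation $x\mapsto\bar x$ relative to $\fg$. We use the norm $|x|^2=-B(x,\theta\bar x)$.

An element of $\fg_\C$ is \emph{semisimple} if it is $\ad$-semisimple, and \emph{nilpotent} if it is $\ad$-nilpotent and lies in $[\fg_\C,\fg_\C]$. A linear form on $\fg_\C$ is nilpotent precisely when it vanishes on some Borel subalgebra. All elements of $\fk$ and of $\fp$ are semisimple, so $\fg_\C$, $\fk_\C$ and $\fg'_\C$ are splittable.

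By the Jacobson--Morozov theorem, for each nilpotent $v\in\fg_\C$ there is $h\in\fg_\C$ with $[h,v]=v$. If $v\in\fp_\C$, we may replace $h$ by its $\fk_\C$-component. Thus
\begin{equation}\label{eq:JM}
v\in[\fk_\C,v]\qquad\text{for every nilpotent }v\in\fp_\C.
\end{equation}

Let $K_\C$ and $K'_\C$ be the groups generated by $\exp\ad(\fk_\C)$ and $\exp\ad(\fk'_\C)$. If $X$ is a $(\fg,K)$-module of finite length, then the center $Z(\fg_\C)$ of $U(\fg_\C)$ acts on $X$ through a finite-dimensional quotient. Moreover, $\V_{\fg_\C}(X)$ is a closed $K_\C$-stable set of nilpotent elements of $\fp_\C$ (see \cite{Vog91}). Conversely, a finitely generated $(\fg,K)$-module on which $Z(\fg_\C)$ acts through a finite-dimensional quotient has finite length, by a classical theorem of Harish-Chandra.

\section{Associated varieties of restrictions}\label{sec:restr}

We deduce Theorem~\ref{thm:closure} from a statement about left ideals.

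\begin{set}\label{set:J}
Let $J$ be a proper left ideal of $U(\fg_\C)$ and $y_1,\dots,y_q$ $(q\geq0)$ semisimple elements of $\fg_\C$ such that:
\begin{enumerate}[(J1)]
\item $J\cap Z(\fg_\C)$ has finite codimension in $Z(\fg_\C)$;
\item for each $j$, some non-zero polynomial in $y_j$ lies in $J$;
\item for each nilpotent $\chi\in\fg_\C^*$ vanishing on $y_1,\dots,y_q$, there is $h\in\fg_\C$ with $[h,J]\subset J$ and $\ad^*(h)\chi=\chi$.
\end{enumerate}
\end{set}

\begin{thm}\label{thm:ideal}
In Setting~\ref{set:J}, let $\fh_\C\subset\fg_\C$ be a splittable subalgebra.
\begin{enumerate}[\rm(1)]
\item $\V(J\cap U(\fh_\C))=\overline{\pr_{\fg\to\fh}(\V(J))}$.
\item $U(\fg_\C)/J$ is finitely generated over $U(\fh_\C)$ if and only if $\V(J)\cap\fh_\C^\perp=\{0\}$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:proofs}. We note at once that
\begin{equation}\label{eq:easy}
\pr_{\fg\to\fh}(\V(J))\subset\V(J\cap U(\fh_\C))
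\end{equation}
for any left ideal $J$, because $\gr(J\cap U(\fh_\C))\subset\gr J$.

\begin{proof}[Proof of Theorem~\ref{thm:closure}]
We may assume $X\neq0$. Let $Y=U(\fh_\C)Y_0$ with $\dim Y_0<\infty$. Choose a finite-dimensional $\fk$-stable subspace $X_0\supset Y_0$ which generates $X$, and put $J=\Ann_{U(\fg_\C)}(X_0)$. Let $y_1,\dots,y_q$ be a basis of $\fk$. Then (J1) and (J2) hold. Since $[\fk_\C,J]\subset J$, condition (J3) follows from \eqref{eq:JM}. By \eqref{eq:ann} and Theorem~\ref{thm:ideal},
\[\V_{\fh_\C}(Y)\subset\V_{\fh_\C}(U(\fh_\C)X_0)=\V(J\cap U(\fh_\C))=\overline{\pr_{\fg\to\fh}(\V_{\fg_\C}(X))}.\]
If $Y_0$ generates $X$, the reverse inclusion is \eqref{eq:easy} for the ideal $\Ann_{U(\fg_\C)}(Y_0)$. This proves (1). As $U(\fh_\C)$ is noetherian, $X$ is finitely generated over it if and only if $U(\fg_\C)/J$ is. This gives (2).
\end{proof}

\begin{cor}
Let $\fh_\C\subset\fg_\C$ be a splittable subalgebra.
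\begin{enumerate}[\rm(1)]
\item If $X$ is a $(\fg,K)$-module of finite length, the associated variety of every finitely generated subquotient of $X|_{\fh_\C}$ lies in $\overline{\pr_{\fg\to\fh}(\V_{\fg_\C}(X))}$.
\item If $I\subset U(\fg_\C)$ is a primitive ideal, then $\V(I\cap U(\fh_\C))=\overline{\pr_{\fg\to\fh}(\V(I))}$.
\end{enumerate}
\end{cor}

\begin{proof}
A finitely generated subquotient is a quotient of a finitely generated submodule, which gives (1). For (2), the ideal $I$ satisfies (J1)--(J3) with $q=0$.
\end{proof}

Part (1) applies in particular to an irreducible $(\fg',K')$-module which receives a non-zero symmetry breaking operator from $X$.

\section{Reduction modulo $p$}\label{sec:modp}

Throughout this section and the next, $J$ and $\fh_\C$ are as in Theorem~\ref{thm:ideal}.

\subsection{Specializations}\label{subsec:spec}
Fix an embedding $\fg_\C\subset\mathfrak{gl}(N,\C)$ in which the center acts by diagonalizable matrices. Semisimple elements are then diagonalizable matrices, and nilpotent elements are nilpotent matrices. Fix a Borel subalgebra $\ft_\C+\fn_\C$ of $\fg_\C$. We may assume that the Cartan subalgebra $\ft_\C$ is diagonal and the nilradical $\fn_\C$ is strictly upper triangular.

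Choose a basis $x_1,\dots,x_n$ of $\fg_\C$, each member of which is semisimple or nilpotent, such that $x_1,\dots,x_r$ is a basis of $\fh_\C$. Choose $d_0$ such that $J\cap U_{d_0}(\fg_\C)$ generates $J$, and a basis $w_1,\dots,w_s$ of this space.

The letter $A$ denotes a finitely generated subring of $\C$ which contains $1/N!$, the matrix entries and structure constants of the $x_i$, and the coefficients of the $w_i$ in the Poincar\'e--Birkhoff--Witt basis. We also require $A$ to contain the inverse of a maximal minor of the $n\times N^2$ matrix formed by the $x_i$. Put
\[\fg_A=\bigoplus_{i\leq n}Ax_i,\qquad\fh_A=\bigoplus_{i\leq r}Ax_i,\qquad J_A=\sum_iU(\fg_A)w_i.\]
Then $\fg_A$ is a direct summand of $\mathfrak{gl}(N,A)$. We say that a statement holds \emph{for large $A$} if it holds whenever $A$ contains a certain finite set of numbers. For example, any given element of $J$ lies in $J_A$ for large $A$.

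A \emph{specialization} is a ring homomorphism from $A$ to a prime field $\F_p$. Necessarily $p>N$. It is essential that the target is the prime field.

\begin{lem}\label{lem:exist}
Every $A$ has a specialization.
\end{lem}

\begin{proof}
By the Nullstellensatz, $A\otimes\mathbb Q$ maps to a number field. Hence $A$ maps to $\mathbb Z[\alpha,1/m]$ for an algebraic integer $\alpha$ and an integer $m\geq1$. The minimal polynomial of $\alpha$, like any non-constant integer polynomial, has a root modulo infinitely many primes. Take one of them which does not divide $m$.
\end{proof}

Given a specialization, let $\F$ be an algebraic closure of $\F_p$. Put $\fg_\F=\fg_A\otimes_A\F\subset\mathfrak{gl}(N,\F)$ and $\fh_\F=\fh_A\otimes_A\F$. Let $J_\F\subset U(\fg_\F)$ be the left ideal generated by the image of $J_A$. Elements of $\fg_A$ or $U(\fg_A)$ and their images are denoted by the same letter.

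\begin{lem}\label{lem:transfer}
Suppose that a first order statement in the language of fields, with parameters in $A$, is true in $\C$. Then, after $A$ is enlarged, it is true in $\F$ for every specialization.
\end{lem}

\begin{proof}
Algebraically closed fields admit elimination of quantifiers, uniformly in the characteristic (Chevalley--Tarski, see \cite[Section 3.2]{Mar02}). So the truth of the statement depends only on which of finitely many elements of $A$ vanish. Invert those which are non-zero.
\end{proof}

The next lemma shows that intersecting with $U(\fh)$ produces no new equations modulo $p$. The proof is a standard use of Gr\"obner bases.

\begin{lem}\label{lem:groebner}
Let $\eta\in\V(J\cap U(\fh_\C))$. For large $A$ and every specialization, $\eta$ has a reduction $\eta_\F\in\fh_\F^*$, and $\eta_\F\in\V(J_\F\cap U(\fh_\F))$. The same holds with $\fg$ in place of $\fh$.
\end{lem}

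\begin{proof}
Order the monomials $x^\alpha=x_1^{\alpha_1}\cdots x_n^{\alpha_n}$ by comparing the tuples
\[(\alpha_{r+1}+\dots+\alpha_n,\ |\alpha|,\ \alpha_1,\dots,\alpha_n)\]
lexicographically. This is a well-ordering compatible with addition of exponents. For each $d$, the monomials in $U_d(\fh_\C)$ form an initial segment. Replacing a product $x_ix_j$ by $[x_i,x_j]$ lowers the second entry of the tuple, and it does not raise the first because $\fh_\C$ is a subalgebra. Hence $x^\alpha x^\beta-x^{\alpha+\beta}$ is an $A$-linear combination of smaller monomials.

Let $\Lambda\subset\mathbb N^n$ be the set of leading exponents of the non-zero elements of $J$. It is stable under addition of $\mathbb N^n$. By Dickson's lemma it is a finite union of sets $\gamma_j+\mathbb N^n$. Choose monic elements $g_j\in J$ with leading exponents $\gamma_j$. Take $A$ so large that $g_j\in U(\fg_A)$ and $\eta(\fh_A)\subset A$. For each $\alpha\in\Lambda$ choose an element $b_\alpha=x^\beta g_j$ with $\beta+\gamma_j=\alpha$. It is monic with leading exponent $\alpha$. Induction on the leading exponent shows that the $b_\alpha$ span $J\cap U(\fg_A)$ over $A$.

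Consequently, every $u\in J_\F$ is a finite sum $\sum c_\alpha b_\alpha$ with $c_\alpha\in\F$. If $u\neq0$, its leading exponent is the largest $\alpha$ with $c_\alpha\neq0$. So if $u\in U_d(\fh_\F)$, every $b_\alpha$ which occurs comes from $J\cap U_d(\fh_A)$. The degree $d$ symbols of these elements vanish at $\eta$. Therefore the degree $d$ symbol of $u$ vanishes at $\eta_\F$. For the last assertion take $r=n$.
\end{proof}

\subsection{The $p$-support}\label{subsec:psupp}
Write $x^{[p]}$ for the $p$-th power of a matrix $x$, and $x^p$ for the $p$-th power in the enveloping algebra. Let $x\in\fg_A$. If $x$ is nilpotent, then $x^{[p]}=0$ in $\mathfrak{gl}(N,\F)$, since $p>N$. If $x$ is semisimple, enlarge $A$ to contain its eigenvalues and the inverses of their non-zero differences. The image of $x$ is then diagonalizable with eigenvalues in $\F_p$, so $x^{[p]}=x$.

From now on $A$ is so large that this applies to all $x_i$ and $y_j$. By Jacobson's formula, $\fg_\F$ and $\fh_\F$ are then closed under $x\mapsto x^{[p]}$.

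We recall the basic facts about the $p$-center (see \cite{Jan98}). There is an injective ring homomorphism
\[\xi\colon S(\fg_\F)\to U(\fg_\F),\qquad\xi(x)=x^p-x^{[p]}\ \ (x\in\fg_\F),\qquad\xi(c)=c^p\ \ (c\in\F),\]
with central image. If $f$ is homogeneous, the principal symbol of $\xi(f)$ is $f^p$. Hence $U_d(\fg_\F)$ is spanned by the elements
\begin{equation}\label{eq:basis}
\xi(f)x^\alpha\qquad\text{with }0\leq\alpha_i<p\text{ and }p\deg f+|\alpha|\leq d.
\end{equation}
The restriction of $\xi$ to $S(\fh_\F)$ is the corresponding map for $\fh_\F$. In particular,
\begin{equation}\label{eq:sub}
\xi(S(\fh_\F))\subset U(\fh_\F).
\end{equation}

\begin{de}
Put $M=U(\fg_\F)/J_\F$ and $\fa=\xi^{-1}(J_\F)$. The \emph{$p$-support} of $M$ is the zero set $\Sigma\subset\fg_\F^*$ of the ideal $\fa$.
\end{de}

Through $\xi$, the module $M$ is finitely generated over $S(\fg_\F)$, with annihilator $\fa$.

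\begin{lem}\label{lem:cone}
If $\Sigma$ is stable under multiplication by $\F^\times$, then $\Sigma=\V(J_\F)$.
\end{lem}

\begin{proof}
By assumption, $\Sigma$ is defined by homogeneous polynomials. If a homogeneous $f$ vanishes on $\Sigma$, then $\xi(f^m)\in J_\F$ for some $m$, so $f^{mp}\in\gr J_\F$. Hence $\V(J_\F)\subset\Sigma$.

Conversely, let $f\in\gr J_\F$ be homogeneous of degree $d$. For $0\leq\alpha_i<p$ let $m_\alpha\in M$ be the image of $x^\alpha$. The symbol $f^px^\alpha$ of $\xi(f)x^\alpha$ lies in $\gr J_\F$. So \eqref{eq:basis} gives
\[\xi(f)m_\alpha=\sum_\beta\xi(a_{\alpha\beta})m_\beta,\qquad p\deg a_{\alpha\beta}<pd+|\alpha|-|\beta|.\]
The polynomial $\det(f\delta_{\alpha\beta}-a_{\alpha\beta})$ annihilates $M$ and therefore vanishes on $\Sigma$. By the degree bounds, its homogeneous part of highest degree is a power of $f$. Since $\Sigma$ is a cone, $f$ vanishes on $\Sigma$.
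\end{proof}

\section{Proofs for arbitrary restrictions}\label{sec:proofs}

\subsection{The $p$-support is a cone}
This is the step where (J1)--(J3) are used. The nilpotence of the points of $\Sigma$, which is proved along the way, reflects the known relation between the $p$-center and the Harish-Chandra center \cite{Vel72}. We give a direct argument.

\begin{prop}\label{prop:cone}
For large $A$ and every specialization, $\Sigma$ is a cone and $\Sigma=\V(J_\F)$.
\end{prop}

\begin{proof}
We first collect finitely many identities over $\C$. By (J2) there are numbers $\mu_{jc}$ with
\begin{equation}\label{eq:y}
\prod_c(y_j-\mu_{jc})\in J.
\end{equation}
Let $z_1,\dots,z_l$ generate the ideal $J\cap Z(\fg_\C)$ of $Z(\fg_\C)$. Let $\gamma_i\in S(\ft_\C)$ be the Harish-Chandra projection of $z_i$, so that $z_i-\gamma_i\in U(\fg_\C)\fn_\C$. The algebra $S(\ft_\C)$ is finite over the image of $Z(\fg_\C)$. By (J1), the $\gamma_i$ therefore generate an ideal of finite codimension in $S(\ft_\C)$. Fix bases $\{t_a\}$ of $\ft_\C$ and $\{e_b\}$ of $\fn_\C$. Then there are numbers $\lambda_{ac}$ with
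\begin{equation}\label{eq:t}
\prod_c(t_a-\lambda_{ac})\in\sum_iU(\fg_\C)z_i+\sum_bU(\fg_\C)e_b.
\end{equation}
Take $A$ so large that it contains the $\mu_{jc}$ and $\lambda_{ac}$, that the $t_a$ and $e_b$ lie in $\fg_A$ and span a subalgebra over $A$, that $z_i\in J_A$, and that \eqref{eq:y} and \eqref{eq:t} hold over $A$. Let $\ft_\F$ and $\fn_\F$ be the spans of the images of the $t_a$ and the $e_b$.

For $\K=\C$ or $\F$, let $\Gamma(\K)$ be the normalizer of $\fg_\K$ in $GL(N,\K)$. It acts on $\fg_\K$, $\fg_\K^*$ and $U(\fg_\K)$. Consider the following statements.
\begin{enumerate}[(T1)]
\item For every $\chi\in\fg_\K^*$ there is $g\in\Gamma(\K)$ which fixes $z_1,\dots,z_l$ and for which $g\chi$ vanishes on $\fn_\K$.
\item Suppose that $\chi\in\fg_\K^*$ vanishes on $y_1,\dots,y_q$ and that some $\Gamma(\K)$-translate of $\chi$ vanishes on $\ft_\K+\fn_\K$. Then for every $c\in\K^\times$ there is $g\in\Gamma(\K)$ which preserves the span of $w_1,\dots,w_s$ and satisfies $g\chi=c\chi$.
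\end{enumerate}
Both hold for $\K=\C$. Indeed, (T1) holds because every element of $\fg_\C$ is moved into $\ft_\C+\fn_\C$ by an inner automorphism. In (T2) the form $\chi$ is nilpotent. Take $h$ as in (J3) and $g=\exp(\tau h)$ with $e^\tau=c$. Then $g$ preserves $J\cap U_{d_0}(\fg_\C)$ and $g\chi=c\chi$. Both statements are of first order with parameters in $A$. By Lemma~\ref{lem:transfer}, they hold for $\K=\F$ when $A$ is large.

Now let $\chi\in\Sigma$, and let $\fm_\chi\subset S(\fg_\F)$ be its maximal ideal. By Nakayama's lemma, $E=M/\xi(\fm_\chi)M$ is a non-zero finite-dimensional $\fg_\F$-module. On it,
\begin{equation}\label{eq:pchar}
x^p-x^{[p]}=\chi(x)^p\qquad(x\in\fg_\F).
\end{equation}
The image of $1$ generates $E$ and is killed by $J_\F$. By \eqref{eq:y}, $y_j$ has an eigenvalue $\mu\in\F_p$ on $E$. Since $y_j^{[p]}=y_j$, we get $\chi(y_j)^p=\mu^p-\mu=0$. Thus $\chi$ vanishes on the $y_j$.

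The $z_i$ are central and lie in $J_\F$, so they kill $E$. Choose $g$ as in (T1), and let $E'$ be the space $E$ with $u\in U(\fg_\F)$ acting as $g^{-1}u$. Conjugation commutes with $x\mapsto x^{[p]}$. Hence $E'$ satisfies \eqref{eq:pchar} with $g\chi$ in place of $\chi$, and it is still killed by the $z_i$. Every $x\in\fn_\F$ has $x^{[p]}=0$ and $(g\chi)(x)=0$, so it acts nilpotently on $E'$. By Engel's theorem the space of $\fn_\F$-invariants in $E'$ is non-zero. The left hand side of \eqref{eq:t} kills this space, so $t_a$ has an eigenvalue in $\F_p$ on $E'$. As $t_a$ is a diagonal matrix over $\F_p$, we have $t_a^{[p]}=t_a$. It follows as before that $(g\chi)(t_a)=0$.

We have shown that $\chi$ satisfies the hypothesis of (T2). So for each $c\in\F^\times$ there is $g'\in\Gamma(\F)$ with $g'J_\F=J_\F$ and $g'\chi=c\chi$. Since $g'$ commutes with $\xi$, it preserves $\Sigma$. Hence $c\chi\in\Sigma$, and Lemma~\ref{lem:cone} completes the proof.
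\end{proof}

\subsection{Proof of Theorem~\ref{thm:ideal}}
(1) One inclusion is \eqref{eq:easy}. Suppose that $\eta\in\V(J\cap U(\fh_\C))$ does not lie in the closure of $\pr_{\fg\to\fh}(\V(J))$. Then there is a homogeneous $f\in S(\fh_\C)$ which vanishes on $\V(J)$ and has $f(\eta)=1$. After replacing $f$ by a power, we may assume that $f$ is the principal symbol of some $u\in J$.

Take $A$ so large that $f\in S(\fh_A)$, that $u\in J_A$, and that Lemma~\ref{lem:groebner} and Proposition~\ref{prop:cone} apply. Choose a specialization by Lemma~\ref{lem:exist}. The reduction $f_\F$ lies in $\gr J_\F$, so it vanishes on $\V(J_\F)=\Sigma$. By the Nullstellensatz and \eqref{eq:sub},
\[\xi(f_\F^m)\in J_\F\cap U(\fh_\F)\]
for some $m\geq1$. This element has principal symbol $f_\F^{mp}$. Lemma~\ref{lem:groebner} now gives $f_\F(\eta_\F)=0$, which contradicts $f(\eta)=1$.

\smallskip
(2) If $\V(J)\cap\fh_\C^\perp=\{0\}$, then $S(\fg_\C)/\gr J$ is finite over $S(\fh_\C)$ by the graded Nakayama lemma. Hence $U(\fg_\C)/J$ is finitely generated over $U(\fh_\C)$.

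Conversely, assume finite generation. Then for some $d$,
\[U_{d+1}(\fg_\C)\subset U(\fh_\C)U_d(\fg_\C)+J.\]
This amounts to finitely many identities, so for large $A$ it also holds over $\F$. Since $\fg_\F U(\fh_\F)\subset U(\fh_\F)U_1(\fg_\F)$, the space $U(\fh_\F)U_d(\fg_\F)+J_\F$ is then a left ideal containing $1$. So $M$ is finitely generated over $U(\fh_\F)$, and hence over $\xi(S(\fh_\F))$. Its submodule $S(\fg_\F)/\fa$ is therefore finite over $S(\fh_\F)$. Thus $\Sigma\cap\fh_\F^\perp$ is a finite set.

Suppose that $0\neq\eta\in\V(J)\cap\fh_\C^\perp$, scaled so that $\eta(x_i)=1$ for some $i$. For large $A$, Lemma~\ref{lem:groebner} (for $\fg$) and Proposition~\ref{prop:cone} show that $\Sigma\cap\fh_\F^\perp$ contains the line through $\eta_\F\neq0$. This is a contradiction.\qed

\section{Projections of nilpotent orbits}\label{sec:closed}

This section is independent of the previous three, and a bar over an element of $\fg_\C$ means complex conjugation.

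\begin{thm}\label{thm:closed}
Let $L\subset\fp_\C$ be a closed $K_\C$-stable set of nilpotent elements such that
\begin{equation}\label{eq:quadric}
B(Pv,Pv)=0\qquad\text{for all }v\in L.
\end{equation}
\begin{enumerate}[\rm(1)]
\item There is $C>0$ such that each $e\in P(L)$ has a preimage $v\in L$ with $|v|\leq C|e|$. In particular, $P(L)$ is closed.
\item For each $e\in P(L)$, the closure of $K'_\C\cdot e$ contains $0$. In particular, $e$ is a nilpotent element of $\fg'_\C$.
\end{enumerate}
\end{thm}

By \eqref{eq:JM}, $L$ is a cone. The proof uses vectors of minimal length in the manner of Kempf and Ness~\cite{KN79}. The new ingredient is a family of vector fields, provided by \eqref{eq:quadric}, which move along the fibers of $P$.

We shall use the following identity. If $y,u\in\fp_\C$ and $[y,u]=0$, then $[[y,\bar y],u]=[y,[\bar y,u]]$, and so
\begin{equation}\label{eq:positive}
B([y,\bar y],[u,\bar u])=B([y,[\bar y,u]],\bar u)=-B([\bar y,u],[y,\bar u])=|[\bar y,u]|^2.
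\end{equation}

\subsection{Vector fields along the fibers}

\begin{lem}\label{lem:field}
Let $v\in L$.
\begin{enumerate}[\rm(1)]
\item $[Pv,v]=0$.
\item For each $z\in\fp_\C$ there is a smooth curve $v(t)$ in $L$ with $v(0)=v$, along which $P$ is constant, and whose velocity at $t=0$ is
\[[Pv,[z,v]]+[P[z,v],v].\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Differentiate \eqref{eq:quadric} along $\exp(t\ad k)v$ for $k\in\fk_\C$. This gives
\[0=B([k,v],Pv)=B(k,[v,Pv]).\]
Since $[v,Pv]\in\fk_\C$ and $B$ is non-degenerate on $\fk_\C$, the claim follows.

(2) For $w\in L$ put $\kappa(w)=[Pw,z]+P[z,w]\in\fk_\C$. The vector field $w\mapsto[\kappa(w),w]$ is tangent to the $K_\C$-orbits. By (1) and the Jacobi identity,
\[[\kappa(w),w]=[Pw,[z,w]]+[P[z,w],w].\]
Applying $P$ gives $[Pw,P[z,w]]+[P[z,w],Pw]=0$. Take for $v(t)$ the integral curve through $v$ in the orbit $K_\C\cdot v$.
\end{proof}

\subsection{Shortest vectors in the fibers}
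Call $v\in L$ \emph{shortest} if $|v|\leq|w|$ for all $w\in L$ with $Pw=Pv$. Since $L$ is a closed cone, each non-empty fiber of $P|_L$ contains a shortest vector, and multiples of shortest vectors are shortest. Let $\fc_\C$ be the centralizer of $\fp'$ in $\fk_\C$. For $v\in\fp_\C$ put
\[m(v)=[v,\bar v]\in\sqrt{-1}\,\fk.\]
Note that $B(x,x)=|x|^2$ for $x\in\sqrt{-1}\,\fk$, and that $B([k,v],\bar v)=B(k,m(v))$ for $k\in\fk_\C$.

\begin{lem}\label{lem:shortest}
If $v\in L$ is shortest, then
\[|Pm(v)|^2=-\operatorname{Re}B(Pv,[m(v),\bar v])\qquad\text{and}\qquad B(\fc_\C,m(v))=0.\]
\end{lem}

\begin{proof}
If a curve in $L$ through $v$ stays in a fiber of $P$, its velocity $\dot v$ at $v$ satisfies $\operatorname{Re}B(\dot v,\bar v)=0$. Lemma~\ref{lem:field} with $z=-\bar v$ provides such a curve with $\dot v=[Pv,m(v)]+[Pm(v),v]$. Hence
\[0=\operatorname{Re}\bigl(B(Pv,[m(v),\bar v])+B(Pm(v),m(v))\bigr),\]
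which is the first formula. For $k\in\fc_\C$ the curve $\exp(t\ad k)v$ also stays in the fiber, because $\exp(t\ad k)$ preserves $B$ and fixes $\fp'$ pointwise. So $\operatorname{Re}B(k,m(v))=0$. Replacing $k$ by $\sqrt{-1}\,k$ gives the second formula.
\end{proof}

\begin{lem}\label{lem:zero}
If $u\in L$ satisfies $Pu=0$, $Pm(u)=0$ and $B(\fc_\C,m(u))=0$, then $u=0$.
\end{lem}

\begin{proof}
Put $T=P[\fk_\C,u]\subset\fp'_\C$. For $y\in\fp'_\C$ and $k\in\fk_\C$ we have $B(y,P[k,u])=B(k,[u,y])$. So the orthogonal space of $T$ in $\fp'_\C$ is
\[T^\perp=\{y\in\fp'_\C:[y,u]=0\}.\]
Since $Pu=0$, we have $P(\exp(t\ad k)u)=tP[k,u]+O(t^2)$. By \eqref{eq:quadric}, all vectors in $T$ are therefore isotropic, and thus $T\subset T^\perp$.

Let $y\in T$. Then $[y,u]=0$. As $[y,\bar y]\in\fg'_\C$ and $Pm(u)=0$, formula \eqref{eq:positive} gives $[\bar y,u]=0$. So $\bar y\in T^\perp$ and $|y|^2=B(y,\bar y)=0$. Hence $T=0$, which means that $u$ commutes with $\fp'$.

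Then $\bar u$ commutes with $\fp'$ too, and $m(u)\in\fc_\C$. The last hypothesis gives $|m(u)|^2=B(m(u),m(u))=0$. Finally, by \eqref{eq:JM} we can write $u=[h,u]$ with $h\in\fk_\C$, and then $|u|^2=B(h,m(u))=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:closed}}
(1) Suppose that there is no such $C$. After rescaling, we find shortest vectors $v_i\in L$ with $|v_i|=1$ and $Pv_i\to0$. A subsequence converges to some $u\in L$ with $|u|=1$ and $Pu=0$. Passing to the limit in Lemma~\ref{lem:shortest} gives $Pm(u)=0$ and $B(\fc_\C,m(u))=0$. This contradicts Lemma~\ref{lem:zero}.

A convergent sequence in $P(L)$ therefore lifts to a bounded sequence in $L$, so $P(L)$ is closed in the Euclidean topology. The set $L$ is a finite union of $K_\C$-orbits, so $P(L)$ is constructible. Hence it is Zariski closed.

\smallskip
(2) The closure of $K'_\C\cdot e$ lies in $P(L)$ by (1). Let $e_0=Pv$, with $v\in L$, be an element of smallest norm in this closure. Minimality gives $B(\fk'_\C,[e_0,\bar e_0])=0$, so $[e_0,\bar e_0]=0$. By Lemma~\ref{lem:field} we have $[e_0,v]=0$, and \eqref{eq:positive} yields $[\bar e_0,v]=0$. Write $v=[h,v]$ as in \eqref{eq:JM}. Then
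\[|e_0|^2=B(v,\bar e_0)=B(h,[v,\bar e_0])=0.\]
So $0$ lies in the closure of $K'_\C\cdot e$. All invariant polynomials on $\fg'_\C$ without constant term then vanish at $e$, which means that $e$ is nilpotent.\qed

\section{Discrete restrictions and Kobayashi's conjecture}\label{sec:conj}

\subsection{A criterion for discrete decomposability}
Let $\Omega'\in Z(\fg'_\C)$ be the Casimir element of $B|_{\fg'}$.

\begin{thm}\label{thm:criterion}
For an irreducible $(\fg,K)$-module $X$ the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $X|_{\fg'}$ is discretely decomposable;
\item $\Omega'$ has an eigenvector in $X$;
\item $B(Pv,Pv)=0$ for all $v\in\V_{\fg_\C}(X)$;
\item $P(\V_{\fg_\C}(X))$ consists of nilpotent elements of $\fg'_\C$.
\end{enumerate}
If they hold, then $P(\V_{\fg_\C}(X))$ is closed.
\end{thm}

As explained in the introduction, (i)$\Rightarrow$(iv) is due to Kobayashi~\cite{Kob98}, and (iv)$\Rightarrow$(i) was proved for linear groups by Kitagawa~\cite{Kit26}.

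\begin{proof}
If (i) holds, $X$ contains an irreducible $\fg'$-submodule, and (ii) follows from Dixmier's form of Schur's lemma. Assume (ii), say $(\Omega'-c)x=0$ with $x\neq0$. Since $x$ generates $X$, the degree two symbol $v\mapsto B(Pv,Pv)$ of $\Omega'-c$ vanishes on $\V_{\fg_\C}(X)$ by \eqref{eq:ann}. This is (iii). Theorem~\ref{thm:closed} shows that (iii) implies (iv) and the last assertion. Clearly (iv) implies (iii).

It remains to deduce (i) from (iii). Let $X_0\subset X$ be a finite-dimensional $\fk$-stable subspace and $J'=\Ann_{U(\fg'_\C)}(X_0)$. By Theorems~\ref{thm:closure} and \ref{thm:closed}, every element of $S(\fg'_\C)^{\fk'}$ without constant term vanishes on $\V(J')$. This algebra of invariants is finitely generated, and $\ad(\fk')$ acts completely reducibly on $S(\fg'_\C)$ and $U(\fg'_\C)$, preserving $J'$. It follows that $(S(\fg'_\C)/\gr J')^{\fk'}$ is finite-dimensional, and hence so is $(U(\fg'_\C)/J')^{\fk'}$. The latter space contains the image of $Z(\fg'_\C)$. So $Z(\fg'_\C)$ acts on $U(\fg'_\C)X_0$ through a finite-dimensional quotient. By Harish-Chandra's theorem, $U(\fg'_\C)X_0$ has finite length. Such submodules exhaust $X$.
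\end{proof}

For minimal holomorphic representations and non-holomorphic symmetric pairs, discretely decomposable restrictions are irreducible \cite[Section 6]{MO}. Combining Theorem~\ref{thm:criterion} with Theorem~\ref{thm:closure}(2), we can decide in general when a restriction has finite length.

\begin{cor}
Let $X$ be an irreducible $(\fg,K)$-module. Then $X|_{\fg'}$ has finite length if and only if $Pv$ is a non-zero isotropic vector for every non-zero $v\in\V_{\fg_\C}(X)$.
\end{cor}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $K'$ has finitely many components, $Y$ is a finite direct sum of irreducible $\fg'$-modules. One of them, say $Y_1$, embeds into $X$. Then $\Omega'$ has an eigenvector in $X$, so $P(\V_{\fg_\C}(X))$ is closed by Theorem~\ref{thm:criterion}. Theorem~\ref{thm:closure} gives
\[\V_{\fg'_\C}(Y_1)=P(\V_{\fg_\C}(X)).\]
The module $Y$ is the sum of finitely many $K'$-translates of $Y_1$. Hence $\V_{\fg'_\C}(Y)=K'\cdot\V_{\fg'_\C}(Y_1)$. As $P(\V_{\fg_\C}(X))$ is $K'$-stable, \eqref{eq:conj} follows.\qed

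\begin{rem}
The theorem remains true when $G$ has finitely many components, provided that $G'$ meets all of them. In that case $X$ is a finite sum of $K'$-translates of an irreducible $\fg$-module which contains a copy of $Y_1$, and the same argument applies. Some such condition is needed, as one sees by restricting a discrete series representation of $SL^{\pm}(2,\R)$ to $SL(2,\R)$.
\end{rem}

\subsection{Two examples}\label{subsec:examples}
Let $X$ be the minimal holomorphic representation of $\fg=\mathfrak{sp}(n,\R)$, and $(W,\omega)$ the standard $2n$-dimensional representation of $\fg_\C$. For $w\in W$ define $\chi_w\in\fg_\C^*$ by $\chi_w(x)=\omega(xw,w)$. Then
\[\V_{\fg_\C}(X)=\{\chi_w:w\in W_+\},\]
where $W_+$ is one of the two $K$-stable Lagrangian subspaces. The lowest $K$-type of $X$ is a line preserved by the stabilizer of $W_+$ in $\fg_\C$.

\subsubsection{The closure in Theorem~\ref{thm:closure} cannot be omitted}
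Let $n=2$, and let $\fg'=\mathfrak{sl}(2,\R)$ act on $W=S^3\C^2$. Let $w_j$ $(j=\pm1,\pm3)$ be weight vectors for $\fk'$. With a suitable choice of sign, $W_+$ is spanned by $w_3$ and $w_{-1}$. For $w=aw_3+bw_{-1}$, the projection of $\chi_w$ has coordinates $(b^2,ab)$ in a suitable basis of $\fp'_\C$. So the projection of $\V_{\fg_\C}(X)$ is
\begin{equation}\label{eq:notclosed}
\{(s,t)\in\C^2:s\neq0\}\cup\{(0,0)\},
\end{equation}
which is not closed.

\subsubsection{Theorem~\ref{thm:main} fails for general reductive subalgebras of $\fg_\C$}
Let $n=3$, and let $\fh_\C=\mathfrak{sl}(2,\C)\oplus\mathfrak{so}(3,\C)$ act on $W=\C^2\otimes\C^3$. Let $w_{i,j}$ $(i=\pm1,\ j=0,\pm2)$ be weight vectors. The span of $w_{1,2}$, $w_{-1,2}$ and $w_{1,0}$ is Lagrangian and stable under a Borel subalgebra of $\fh_\C$. After conjugating $\fh_\C$ by an element of $Sp(W)$, we may assume that this span is $W_+$. The lowest $K$-type of $X$ then generates a highest weight module for $\fh_\C$. This module has finite length, so $X$ contains an irreducible $\fh_\C$-submodule $Y$.

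For $w=aw_{1,2}+bw_{-1,2}+cw_{1,0}$, a comparison of weights shows that $\chi_w|_{\fh_\C}$ has only two coordinates which do not vanish identically. They are non-zero multiples of $c^2$ and $bc$. The projection of $\V_{\fg_\C}(X)$ is again the set \eqref{eq:notclosed}, and so it differs from the closed set $\V_{\fh_\C}(Y)$. Thus \eqref{eq:conj} depends on the compatibility of $G'$ with the Cartan involution.

\end{document}
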